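\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\Fh}{\widehat{F}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[2]{\lVert#1\rVert_{\underline{L}^2(#2)}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

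\begin{document}

\title[Elasticity and elliptic systems in high contrast]{Elasticity and Elliptic Systems in High Contrast Homogenize at a Polynomial Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a random, uniformly monotone elliptic system with unit range of dependence and contrast $\Lambda$ homogenizes at a length bounded by a power of $\Lambda$. This power and the exponent of the convergence rate are absolute constants. The system may be nonlinear and nonsymmetric, and may contain a bulk modulus with arbitrary random values in $[0,\infty]$. For linear systems we deduce large-scale estimates of the displacement gradient and the pressure, in the interior and at bumpy boundaries, with minimal scale and constants polynomial in $\Lambda$. A polynomial length was previously known for scalar linear equations. The proof of the rate uses no iteration over scales. It rests on the combinatorial inequality behind the recent solution of the Aaronson--Ambainis conjecture.
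\end{abstract}

\maketitle
\pagestyle{plain}
\tableofcontents

\section{Introduction}

\subsection{Motivations}
The displacement $u$ of a heterogeneous elastic body in equilibrium solves
\begin{equation}\label{eq.phys}
\nabla\cdot a(x,\nabla u)+\nabla\big(\lambda(x)\nabla\cdot u\big)=0 .
\end{equation}
Here $\lambda(x)\in[0,\infty]$ measures the resistance to changes of volume, and we assume that $a(x,0)=0$ and
\begin{equation}\label{cond.a}
(a(x,\xi)-a(x,\xi'))\cdot(\xi-\xi')\ge|\xi-\xi'|^2,\qquad |a(x,\xi)-a(x,\xi')|\le\Lambda_0|\xi-\xi'| .
\end{equation}
For $\lambda\equiv0$ this is a general monotone elliptic system, and for $\lambda\equiv\infty$ it is a Stokes system. If the coefficients are random, the body looks homogeneous above some length. The basic quantitative problem is to bound this length when the material parameters become extreme.

Gu and Zhuge \cite{GZ} solved this problem for one parameter. For linear symmetric $a$ and $\lambda_0\le\lambda\le\lambda_0+\Lambda_0$, they obtained an algebraic rate and large-scale Lipschitz and pressure estimates that are uniform in $\lambda_0$. Their constants and exponents depend in an unspecified way on $\Lambda_0$, as in most of the quantitative theory \cite{GO,AS,AM,AKM,GNO,FN}. For a composite such as filled rubber, $\Lambda_0$ is also very large. Following the constants through the classical proofs gives a length that is at least exponential in a power of $\Lambda_0$; see the discussion in \cite{AK,AKL}.

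For the scalar linear equation, Armstrong and Kuusi \cite{AK} proved the bound $\exp(C\log^2(1+\Lambda_0))$. They conjectured a polynomial bound, which they described as perhaps the most important open problem in quantitative homogenization. Armstrong, Kuusi and Loher \cite{AKL} recently proved it, again for the scalar linear equation, with an exponent depending on the dimension. Both works use affine changes of variables that make the coarse-grained matrix well conditioned at each scale. This device has no counterpart for systems. An elasticity tensor may be stiff for some strains and soft for others in a way that no change of coordinates repairs, and near incompressibility is only the simplest example.

In this paper we prove the polynomial bound for all systems of the form \eqref{eq.phys}--\eqref{cond.a}, with no restriction on $\lambda$.

\subsection{General constitutive laws}
We work with a mixed formulation that is stable under homogenization. Fix $m\ge d\ge2$; in elasticity $m=d$. Let $I\in\R^{m\times d}$ have entries $\delta^\alpha_i$, and put $\tr\xi=I\cdot\xi$ and $\nabla\cdot u=\tr\nabla u$ for $u:\R^d\to\R^m$. On the space $\Y=\R^{m\times d}\times\R$ of pairs $Y=(\xi,\pi)$, define the skew-symmetric map
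\[
JY=(\pi I,-\tr\xi).
\]

\begin{definition}
A \emph{law of contrast} $\Lambda\ge1$ is a map $M:\Y\to\Y$ such that $M(0)=0$ and
\begin{equation}\label{cond.M}
(M(Y)-M(Y'))\cdot(Y-Y')\ge\max\big\{|\xi-\xi'|^2,\ \Lambda^{-1}|M(Y)-M(Y')|^2\big\}
\end{equation}
for all $Y=(\xi,\pi)$ and $Y'=(\xi',\pi')$. A \emph{medium} is a family $M(x,\cdot)$ of such laws, measurable in $x$. We write $F=M+J$, and $F(Z)$ for the field $F(x,Z(x))$. A field $Z=(\nabla u,p)$ with $u\in H^1(U;\R^m)$ and $p\in L^2(U)$ is a \emph{solution} in $U$ if
\begin{equation}\label{eq.main}
F(Z)=(\sigma,c),\qquad\text{where } \nabla\cdot\sigma=0 \text{ in } U \text{ and } c \text{ is a constant}.
\end{equation}
\end{definition}

Every law is $\Lambda$-Lipschitz, and no coercivity in $\pi$ is required. The system \eqref{eq.phys} is the case $c=0$ of \eqref{eq.main}, with
\begin{equation}\label{eq.reduction}
M(x,Y)=\big(2d\,a(x,\xi)-(\tr\xi)I,\ \kappa(x)\pi\big),\qquad \kappa=\frac1{1+2d\lambda}\in[0,1],
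\end{equation}
and with $p=(1+2d\lambda)\nabla\cdot u$ where $\lambda<\infty$. This medium has contrast $\Lambda=(3d\Lambda_0)^2$, whatever $\lambda$ is. Equations with fewer than $d$ unknowns are included by appending Laplace equations. A linear elasticity tensor, which is coercive only on symmetric matrices, is included by adding $\frac12((\tr\xi)I-\xi^T)$. This term is divergence free on gradients and restores \eqref{cond.a} up to a constant factor.

For a bounded Lipschitz domain $U$, let $L^2_0(U)$ denote the functions in $L^2(U)$ of mean zero, and set
\begin{align*}
\V(U)&=\{(\nabla\phi,q):\ \phi\in H^1_0(U;\R^m),\ q\in L^2_0(U)\},\\
\W(U)&=\Big\{(\sigma,0)\in L^2(U;\Y):\ \int_U\sigma\cdot\nabla\phi=0\ \text{ for all }\phi\in H^1(U;\R^m)\Big\}.
\end{align*}
These spaces are orthogonal and consist of fields of mean zero. Equation \eqref{eq.main} says that $F(Z)\perp\V(U)$. If $U$ is $\R^d$ or a half-space, $\V(U)$ is the closure of $\nabla C^\infty_c(U;\R^m)\times L^2(U)$ in $L^2(U;\Y)$. We write $\av{Z}{U}=(\fint_U|Z|^2)^{1/2}$. All cubes have sides parallel to the axes.

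\subsection{Rates and regularity in homogenization}
Let $\Omega$ be the set of media of contrast $\Lambda$ on $\R^d$. For $U$ open, let $\mathcal F_U$ be generated by the maps $M\mapsto\int M(x,Y)\varphi(x)\,dx$, with $Y\in\Y$ and $\varphi\in C_c^\infty(U)$. Our only assumptions on the probability measure $\PP$ on $(\Omega,\mathcal F_{\R^d})$ are the following.
\begin{itemize}
\item Stationarity: $\PP$ is invariant under translations by $\Z^d$.
\item Unit range of dependence: $\mathcal F_U$ and $\mathcal F_{U'}$ are independent if $\operatorname{dist}(U,U')\ge1$.
\end{itemize}
For a nonnegative random variable, $X\le\OO_s(\theta)$ means $\E\exp((X/\theta)^s)\le2$.

Given a cube $Q$ and $Y\in\Y$, let $Z_{Q,Y}$ be the unique solution in $Y+\V(Q)$. It has affine boundary displacement and prescribed mean pressure. Our main theorem says that its flux is nearly the sum of a deterministic constant and a self-equilibrated stress.

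\begin{theorem}\label{thm.cell}
There exist a deterministic law $\Mh$ of contrast $\Lambda$ and a constant $C=C(d,m)$ with the following property. Put $\Fh=\Mh+J$ and
\[
\delta(Q,Y)=\min_{W\in\W(Q)}\av{F(Z_{Q,Y})-\Fh(Y)-W}{Q}.
\]
Then, for every cube $Q$ of side $R\ge1$ and every $Y\in\Y$,
\begin{equation}\label{est.cell}
\E\Big|\fint_QM(Z_{Q,Y})-\Mh(Y)\Big|^2\le\E\,\delta(Q,Y)^2\le C\Lambda^{10}R^{-1/17}|Y|^2 .
\end{equation}
\end{theorem}

Thus any fixed accuracy is reached at the length $C\Lambda^{170}$, in every dimension. The numerical exponents have not been optimized, but some power of $\Lambda$ is necessary. Indeed, consider a conductivity equal to $\Lambda$ on a periodic array of separated cubes and to $1$ elsewhere. Its effective coefficient stays bounded as $\Lambda\to\infty$, while affine data on a face of $Q$ that cuts the inclusions can cost $c\Lambda/R$ per unit volume.

The quantity $\delta$ controls the error in general boundary value problems. Put $F^\e(x,\cdot)=F(x/\e,\cdot)$. Let $D$ be a bounded Lipschitz domain and $Z_*=(\nabla f,\pi)$, with $f\in H^1(D;\R^m)$ and $\pi\in\R$; or let $D=\R^d$ and $Z_*=0$. For a deterministic load $G\in L^2(D;\Y)$, define $Z^\e=(\nabla u^\e,p^\e)$ and $Z^0=(\nabla u^0,p^0)$ in $Z_*+\V(D)$ by
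\begin{equation}\label{eq.bvp}
F^\e(Z^\e)-G\perp\V(D),\qquad \Fh(Z^0)-G\perp\V(D).
\end{equation}
In a bounded domain we thus prescribe $u=f$ on $\partial D$ and the mean pressure, and leave the constant $c$ free. This replaces the compatibility condition of the Stokes system.

\begin{theorem}\label{thm.rate}
Let $0<s<1/2$ and suppose that $Z^0\in H^s(D)$. Then for $0<\e\le1$,
\[
\norm{Z^\e-Z^0}_{H^{-1}(D)}+\norm{F^\e(Z^\e)-\Fh(Z^0)}_{H^{-1}(D)}\le\OO_2\big(C\Lambda^6\e^{s/18}\norm{Z^0}_{H^s(D)}\big),
\]
where $C=C(d,m,s,D)$. If $D$ is bounded, $\norm{u^\e-u^0}_{L^2(D)}$ obeys the same bound. If $D=\R^d$ and $G\in H^s$, the hypothesis on $Z^0$ holds, with $\norm{Z^0}_{H^s}\le C\Lambda\norm{G}_{H^s}$.
\end{theorem}

We turn to regularity, for which we assume that the laws $M(x,\cdot)$ are linear. They need not be symmetric.

\begin{theorem}\label{thm.int}
Let the medium be linear. There exist $\nu=\nu(d)$, $C=C(d,m)$ and a random variable $\X\le\OO_d(C\Lambda^\nu)$ such that, for every $\e>0$, every solution $(\nabla u,p)$ in $B_2$ for the medium $M(\cdot/\e)$, and every $r\in[\e\X,1]$,
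\[
\fint_{B_r}\big(|\nabla u|^2+|p|^2\big)\le C\Lambda^\nu\fint_{B_2}\big(|\nabla u|^2+|p|^2\big).
\]
\end{theorem}

At the boundary we use the class of domains introduced in \cite{GZ}. It contains the $C^{1,\alpha}$ domains and the bumpy domains of \cite{KP}. Write $D_r=D\cap B_r$.

\begin{definition}
Let $0\in\partial D$, and suppose that in $B_{r_0}$, after a rotation, $D$ is the region above a graph with Lipschitz constant $L_0$. Let $\alpha\in(0,1]$ and $\zeta(r)=C_0(r^\alpha+(\e/r)^\alpha)$. We call $D$ \emph{$\e$-scale $C^{1,\alpha}$ at $0$} if for each $r\in(\e,r_0)$ there is a unit vector $n_r$ with
\[
\{x\cdot n_r>r\zeta(r)\}\cap B_r\subset D_r\subset\{x\cdot n_r>-r\zeta(r)\}.
\]
\end{definition}

We say that a solution in $D_r$ \emph{vanishes on $\partial D$} if the extension of $u$ by zero belongs to $H^1(B_r)$.

\begin{theorem}\label{thm.bdry}
Let the medium be linear. There exist $\nu=\nu(d,\alpha)$, a constant $C$ depending only on $d,m,\alpha,C_0,r_0,L_0$, and a random variable $\X\le\OO_d(C\Lambda^\nu)$ with the following property. Let $D$ be $\e$-scale $C^{1,\alpha}$ at $0$, and let $(\nabla u,p)$ be a solution in $D_2$ for $M(\cdot/\e)$ that vanishes on $\partial D$. Then for every $r\in[\e\X,1]$,
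\[
\fint_{D_r}\big(|\nabla u|^2+|p|^2\big)\le C\Lambda^\nu\fint_{D_2}\big(|\nabla u|^2+|p|^2\big).
\]
\end{theorem}

\begin{remark}
In the setting of \cite{GZ} one can move $\lambda-\lambda_0$ into $a$, so that $\kappa$ in \eqref{eq.reduction} is constant. Subtracting a constant from $p$ then preserves \eqref{eq.main}, and Lemma \ref{lem.Necas} bounds the oscillation of $p$ by $\nabla u$. Theorems \ref{thm.int} and \ref{thm.bdry} therefore give the two main estimates of \cite{GZ}, with polynomial constants and with the endpoint integrability $s=d$.
\end{remark}

\begin{remark}
For scalar linear equations our results give a second proof that the homogenization length is polynomial. They do not contain all of \cite{AKL}. That paper also treats coefficients that are elliptic only in a coarse-grained sense, and its energy estimate on adapted ellipsoids has a constant independent of the contrast.
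\end{remark}

\subsection{New ingredients of the proofs}
The starting point is an elementary estimate. If the medium is changed arbitrarily on a set $S$, a solution $Z$ changes by at most $C\Lambda^2\norm{Z}_{L^2(S)}$. In the language of query complexity, the energy density is a \emph{fractional certificate} for every linear functional of the solution.

Sensitivity arguments in homogenization \cite{GO,GNO,FN} use such an estimate for one cell at a time. They then have to rule out concentration of the energy in a few cells. For systems this is done by hole filling or by Meyers' estimate, whose exponents degenerate as $\Lambda\to\infty$. We use the estimate for \emph{all} sets $S$ at once. Then it suffices that the \emph{expected} energy be evenly spread, which follows from stationarity. For $N$ independent cells we obtain a variance of order $\Lambda^6N^{-1/5}$, without any regularity theory.

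The combinatorial tool that permits this is due to Turturean \cite{Tur}, who used it to prove the conjecture of Aaronson and Ambainis \cite{AA}; see also the exposition \cite{BDST}. We include the special case that we need, with the short determinant proof given by Huffstutler, Miloschewsky and Podder \cite{HMP}. We then adapt their thresholding argument to quadratic certificates on arbitrary product spaces.

To obtain independent cells, we erase the medium on a grid of thin corridors and average over the position of the grid, as in De Giorgi's slicing argument. We apply the variance bound to each low Fourier mode of the periodic corrector and of its flux. This shows that both have small potentials and can be cut off, which proves Theorem \ref{thm.cell} at a single scale.

The regularity theorems follow the excess decay scheme of \cite{AL,AS,Shen,GZ}. The boundary perturbation in \cite{GZ} relies on Meyers' estimate, which would cost an exponential in $\Lambda$. We avoid it by measuring the whole excess in $H^{-1}$ and arguing by duality.

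\subsection{Organization of the paper}
Section 2 contains the deterministic estimates and Section 3 the variance bound. Theorems \ref{thm.cell} and \ref{thm.rate} are proved in Section 4, and Theorems \ref{thm.int} and \ref{thm.bdry} in Section 5. The constants $C$ and $\nu$ may change from line to line and never depend on $\Lambda$, $\e$ or $\PP$.

\section{Variational Solutions and Energy Estimates}

For bounded $U$, the space $H^{-1}(U)$ carries the norm dual to $\norm{\nabla\cdot}_{L^2}$ on $H^1_0(U)$. We recall the inequality of Ne\v cas, which is dual to the solvability of the divergence equation \cite[Sections III.3 and IV.3]{Galdi}.

\begin{lemma}\label{lem.Necas}
If $U$ is a bounded Lipschitz domain and $q\in L^2_0(U)$, then
\[
\norm{q}_{L^2(U)}\le C\sup\Big\{\int_Uq\,\nabla\cdot\psi:\ \psi\in C_c^\infty(U;\R^d),\ \norm{\nabla\psi}_{L^2}\le1\Big\}.
\]
The constant is invariant under dilations, and is uniform among domains that are star-shaped with respect to a ball of radius comparable to their diameter. In $\R^d$ and in a half-space, the inequality holds for all $q\in L^2$.
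\end{lemma}

\subsection{Energy estimates}
For a cube $Q$, let $\V_\per(Q)=\nabla H^1_\per(Q;\R^m)\times L^2_0(Q)$. In the next lemma $\V$ is $\V(U)$ or $\V_\per(Q)$, and the norms are $L^2$ norms.

\begin{lemma}\label{lem.energy}
If $Z,Z',G\in L^2$ satisfy $Z-Z'\in\V$ and $F(Z)-F(Z')-G\perp\V$, then
\begin{equation}\label{est.energy}
\norm{Z-Z'}+\norm{F(Z)-F(Z')}\le C\Lambda\norm{G}.
\end{equation}
For any $Z_*,G\in L^2$, there is a unique $Z\in Z_*+\V$ with $F(Z)-G\perp\V$.
\end{lemma}

\begin{proof}
Put $V=Z-Z'=(\nabla\phi,q)$ and $B=M(Z)-M(Z')$. Since $JV\cdot V=0$, we have $\int B\cdot V=\int G\cdot V$. Testing with $(\nabla\psi,0)$ and using Lemma \ref{lem.Necas} gives $\norm q\le C(\norm B+\norm G)$. By \eqref{cond.M},
\[
\norm V^2+\norm B^2\le C\Lambda\int B\cdot V+C\norm G^2\le C\Lambda\norm G\norm V+C\norm G^2,
\]
and \eqref{est.energy} follows.

For $t>0$, the problem $F(Z_*+V_t)+tV_t-G\perp\V$ is Lipschitz and strongly monotone in $V_t\in\V$, so it is solved by a contraction. By \eqref{est.energy},
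\[
\norm{V_t}\le C\Lambda\big(\norm{G-F(Z_*)}+t\norm{V_t}\big),\qquad \norm{V_t-V_{t'}}\le C\Lambda\norm{tV_t-t'V_{t'}}.
\]
Hence $V_t$ converges as $t\to0$, and the limit gives the solution.
\end{proof}

The construction also shows that the solution is a measurable function of the restriction of $M$ to the domain.

\begin{lemma}\label{lem.cert}
Let $\V$ be $\V(Q)$ or $\V_\per(Q)$, and let $Z\in Y+\V$ satisfy $F(Z)\perp\V$. Then
\begin{equation}\label{est.apriori}
\av ZQ+\av{F(Z)}Q\le C\Lambda|Y|.
\end{equation}
If $Z'$ solves the same problem for a medium $M'$ that agrees with $M$ outside a set $S$, then
\begin{equation}\label{est.cert}
\av{Z-Z'}Q+\av{F(Z)-F'(Z')}Q\le C\Lambda^2\av{\one_SZ}Q .
\end{equation}
\end{lemma}

\begin{proof}
Write $Z=(\nabla u,p)$. Since $\fint Z=Y$ and $J$ is skew-symmetric,
\begin{equation}\label{eq.Hill}
\fint_QM(Z)\cdot Z=\fint_QF(Z)\cdot Z=\fint_QF(Z)\cdot Y=\fint_QM(Z)\cdot Y .
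\end{equation}
By \eqref{cond.M}, both $\av{M(Z)}Q$ and $\av{\nabla u}Q$ are at most $\Lambda|Y|$. Lemma \ref{lem.Necas} then bounds the pressure, which proves \eqref{est.apriori}. For \eqref{est.cert}, apply Lemma \ref{lem.energy} to $F'$ with $G=M'(Z)-M(Z)$, and note that $|G|\le2\Lambda\one_S|Z|$.
\end{proof}

\subsection{A generalized Caccioppoli inequality}
The rest of this section is used only in Section 5. As in \cite{GZ}, the pressure enters the right-hand side through a negative norm.

\begin{lemma}\label{lem.Cacc}
Let $D=\R^d$, or let $D$ agree in $B_r$ with the region above a graph through $0$ with Lipschitz constant $L_0$. If $Z$ is a solution in $D_r$ that vanishes on $\partial D$, then
\[
\norm Z_{L^2(D_{c_0r})}\le C\Lambda^2r^{-1}\norm{\one_DZ}_{H^{-1}(B_r)},
\]
where $c_0>0$ and $C$ depend only on $d,m,L_0$.
\end{lemma}

\begin{proof}
Let $K_t=\{|x'|<t,\ |x_d|<(2L_0+2)t\}$ and $U_t=D\cap K_t$. By scaling we may take for $r$ a fixed number such that $K_2\subset B_r$. Lemma \ref{lem.Necas} holds uniformly in $U_t$ for $1\le t\le2$. Put $w=\norm{\one_DZ}_{H^{-1}(B_r)}$.

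Lemma \ref{lem.Necas} in $B_r$ gives $\norm{u-\fint_{B_r}u}_{L^2(B_r)}\le Cw$. In the interior case we subtract the mean from $u$. In the boundary case $u$ vanishes on a fixed fraction of $B_r$. In both cases we obtain $\norm u_{L^2(B_r)}\le Cw$.

Let $1\le s<t\le2$. By Lemma \ref{lem.Necas} and the equation, $\norm{p-\fint_{U_s}p}_{L^2(U_s)}\le C\norm{M(Z)}_{L^2(U_s)}$. Testing $p$ against a fixed bump function in $U_1$ controls the mean. Hence
\begin{equation}\label{est.C1}
\norm Z^2_{L^2(U_s)}\le C\Lambda\int_{U_s}M(Z)\cdot Z+Cw^2 .
\end{equation}
Take $\eta\in C_c^\infty(K_t)$ with $0\le\eta\le1$, $\eta=1$ on $K_s$ and $|\nabla\eta|\le C/(t-s)$. Pairing $F(Z)=(\sigma,c)$ with $(\nabla(\eta^2u),\eta^2p)$ gives
\[
\int_D\eta^2M(Z)\cdot Z=c\int_D\eta^2p-\int_D\sigma\cdot(u\otimes\nabla\eta^2)\le\frac{C\Lambda w}{t-s}\norm Z_{L^2(U_t)} .
\]
Together with \eqref{est.C1}, this yields
\[
\norm Z^2_{L^2(U_s)}\le\tfrac12\norm Z^2_{L^2(U_t)}+C\Lambda^4(t-s)^{-2}w^2.
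\]
Iteration along the radii $2-(3/4)^k$ gives $\norm Z_{L^2(U_1)}\le C\Lambda^2w$.
\end{proof}

\subsection{Estimates for constant coefficients}\label{ss.const}
For a linear map, the inequality $|MY|^2\le\Lambda\,Y\cdot MY$ is equivalent to $\norm{M-\Lambda/2}\le\Lambda/2$. Hence $M^T$ is a law of contrast $\Lambda$ whenever $M$ is. The reflection $(\xi,\pi)\mapsto(\xi,-\pi)$ preserves $\V$, $\W$ and the class of laws, and conjugates $-J$ to $J$. Consequently, \emph{every result about $F=M+J$ also applies to $F^T=M^T-J$.}

\begin{lemma}\label{lem.const}
Let $M$ be a linear law independent of $x$. Let $T$ be $\R^d$ or a half-space with $0\in\partial T$. There are constants $C,c_1>0$ depending on $d,m$, and $\nu=\nu(d)$, such that the following hold.
\begin{itemize}
\item[(i)] If $G\in L^2(T)$, $Z\in\V(T)$ and $FZ-G\perp\V(T)$, then $\norm Z_{H^1(T)^*}\le C\Lambda^\nu\norm G_{H^1(T)^*}$.
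\item[(ii)] If $Z$ is a solution in $T\cap B_1$ that vanishes on $\partial T$, then
\begin{align*}
\norm Z_{L^\infty(T\cap B_{c_1})}&\le C\Lambda^\nu\norm{\one_TZ}_{H^{-1}(B_1)},\\
\norm{\nabla Z}_{L^\infty(T\cap B_{c_1})}&\le C\Lambda^\nu\inf_{Y\in\Y}\norm{\one_T(Z-Y)}_{H^{-1}(B_1)}.
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
We treat $T=\{x_d>0\}$. The case of $\R^d$ is simpler, since all directions are tangential. For $Y=(\xi,\pi)$ with $FY=(\sigma,c)$, set
\[
\mathcal TY=(\xi e_1,\dots,\xi e_{d-1},\sigma e_d,c).
\]
We claim that $|Y|\le C\Lambda^2|\mathcal TY|$. Suppose first that $\xi=v\otimes e_d$. Then $Y\cdot MY=v\cdot\sigma e_d+\pi c\le|Y||\mathcal TY|$ and $|\pi|\le|\sigma e_d|+|MY|$. So \eqref{cond.M} gives $|Y|\le C\Lambda|\mathcal TY|$. The general case follows by subtracting the tangential part of $\xi$.

Now suppose that $Z=(\nabla u,p)$, and that $FZ-G$ has a divergence-free first component and a constant second component. Then $\partial_d\mathcal TZ$ is a linear combination of $\nabla G$ and the tangential derivatives of $Z$. By the claim, in the sense of distributions in $T$,
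\begin{equation}\label{eq.normal}
\partial_dZ=\sum_{i<d}B_i\partial_iZ+B_0\nabla G,
\end{equation}
where the $B_i$ are constant matrices of norm at most $C\Lambda^3$.

(i) If $G\in H^1(T)$, Lemma \ref{lem.energy} bounds the tangential difference quotients of $Z$. With \eqref{eq.normal}, this shows that the solution operator $G\mapsto Z$ has norm at most $C\Lambda^\nu$ on $H^1(T)$. Its $L^2$ adjoint is the solution operator for $F^T$, which obeys the same bound. Thus (i) follows by duality.

(ii) Lemma \ref{lem.Cacc} bounds $Z$ in $L^2$ on a smaller ball. A tangential difference quotient of $Z$ is again a solution that vanishes on $\partial T$, and its $H^{-1}$ norm is controlled by the $L^2$ norm of $Z$. Repeated use of Lemma \ref{lem.Cacc} therefore bounds the tangential derivatives of order up to $d+2$. The other derivatives are given by \eqref{eq.normal}. Sobolev embedding now proves the first estimate, and the second with $Y=0$.

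The constant fields $(v\otimes e_d,\pi)$ are solutions that vanish on $\partial T$, so they may be subtracted from $Z$. For a general $Y=(\xi,\pi)$ it remains to show that
\[
|\xi e_i|\le C\norm{\one_T(Z-Y)}_{H^{-1}(B_1)}\qquad(i<d).
\]
Fix $\varphi\in C_c^\infty(B_1)$ with $\int_{\partial T}\varphi=1$. Since $u=0$ on $\partial T$, we have $\int_T(\partial_iu\,\partial_d\varphi-\partial_du\,\partial_i\varphi)=0$. Hence
\[
\xi e_i=\int_T\big((\partial_iu-\xi e_i)\partial_d\varphi-(\partial_du-\xi e_d)\partial_i\varphi\big),
\]
which gives the bound.
\end{proof}

\section{Certificates and Concentration}

\subsection{A lemma on the discrete cube}
For $x\in\{\pm1\}^N$ and $S\subset\{1,\dots,N\}$, let $x^S$ be obtained from $x$ by reversing the signs in $S$, and put $x^i=x^{\{i\}}$. For $A\subset\{\pm1\}^N$, let $|\partial A|$ be the number of pairs $(x,i)$ with $x\in A$ and $x^i\notin A$.

The next lemma is not new. It is an unweighted form of the key step in \cite{Tur}, which is related to Reimer's butterfly lemma (see \cite{BDST}). The proof is taken from \cite{HMP}.

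\begin{lemma}\label{lem.route}
Let $A\subset\{\pm1\}^N$. For each $x\in A$, let $T_x$ be a set of indices such that $x^S\in A$ for all $S\subset T_x$, and put
\[
k(x)=\min\big\{\#\{i:z_i=x_i\}:\ z\in A,\ z_i=-x_i\text{ for all }i\in T_x\big\}.
\]
Then $\sum_{x\in A}k(x)\le|\partial A|$.
\end{lemma}

\begin{proof}
Consider the $A\times A$ matrix $P_{xz}=\prod_{i:\,x_i=z_i}t_i$ in the variables $t_1,\dots,t_N$. If $x^S\in A$ for all $S\subset T$, then factoring the sum coordinate by coordinate gives
\begin{equation}\label{eq.rows}
\sum_{S\subset T}\Big(\prod_{i\in S}(-t_i)\Big)P_{x^Sz}=\one_{\{z_i=-x_i\text{ for all }i\in T\}}\,P_{xz}\prod_{i\in T}(1-t_i^2).
\end{equation}
Let $n_i$ be the number of edges $\{x,x^i\}$ contained in $A$. For fixed $i$ these edges are disjoint. One row operation \eqref{eq.rows} with $T=\{i\}$ for each of them shows that $(1-t_i^2)^{n_i}$ divides $\det P$. These factors are pairwise coprime, so their product divides $\det P$.

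Now set all $t_i$ equal to $t$. The determinant becomes a polynomial $\Delta(t)$ divisible by $(1-t^2)^{\sum n_i}$. Its degree is exactly $N|A|$, since only the diagonal contributes to this power.

Replace every row $x$ by the combination \eqref{eq.rows} of the original rows, with $T=T_x$. This multiplies $P$ on the left by a polynomial matrix that equals the identity at $t=0$. So it does not change the order of vanishing of the determinant at $0$. The new row $x$ is divisible by $t^{k(x)}$, and therefore $t^{\sum k(x)}$ divides $\Delta$. Comparing degrees, we find $\sum k(x)\le N|A|-2\sum n_i=|\partial A|$.
\end{proof}

\subsection{A variance estimate}

\begin{lemma}\label{lem.var}
Let $X=(X_1,\dots,X_N)$ have independent coordinates, with values in arbitrary measurable spaces. Let $f$ and $c_1,\dots,c_N\ge0$ be real measurable functions on the product, with $\sum_ic_i\le1$ and $\E c_i(X)\le1/N$. Suppose that for every set $S$ of indices,
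\begin{equation}\label{cond.cert}
|f(x)-f(y)|^2\le\sum_{i\in S}c_i(x)\qquad\text{whenever $x$ and $y$ agree outside $S$}.
\end{equation}
Then $\Var f(X)\le6N^{-1/5}$.
\end{lemma}

\begin{proof}
Let $X'$ be an independent copy of $X$. Fix $\tau>0$ and define
\[
\rho(x,y)=\Big(\sum_ic_i(x)\one_{\{c_i(y)>\tau\}}\Big)^{1/2}.
\]
By independence and Markov's inequality,
\begin{equation}\label{est.rho}
\E\rho(X,X')^2\le(\tau N)^{-1}.
\end{equation}

For $\omega\in\{\pm1\}^N$, let $X^\omega$ have $i$th coordinate $X_i$ if $\omega_i=1$, and $X_i'$ otherwise. For each $\omega$, the pair $(X^\omega,X^{-\omega})$ has the law of $(X,X')$. Freeze $(X,X')$ and put
\[
g(\omega)=f(X^\omega),\qquad\rho(\omega)=\rho(X^\omega,X^{-\omega}),\qquad A_t=\{\omega:g(\omega)>t\}.
\]
Call $\omega$ \emph{marked at level $t$} if $g(-\omega)<t<g(\omega)-\rho(\omega)$. For marked $\omega$ set $T_\omega=\{i:c_i(X^{-\omega})>\tau\}$, and for the other $\omega\in A_t$ set $T_\omega=\emptyset$. By \eqref{cond.cert} at $X^\omega$, reversing signs in $T_\omega$ changes $g(\omega)$ by at most $\rho(\omega)$. So Lemma \ref{lem.route} applies to $A_t$.

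Let $\omega$ be marked, and let $z\in A_t$ agree with $-\omega$ on $T_\omega$. By \eqref{cond.cert} at $X^{-\omega}$,
\[
(t-g(-\omega))^2\le(g(z)-g(-\omega))^2\le\tau\,\#\{i:z_i=\omega_i\}.
\]
Lemma \ref{lem.route} therefore gives
\[
\sum_{\omega\text{ marked at level }t}(t-g(-\omega))^2\le\tau|\partial A_t|.
\]
Integrate over $t\in\R$. Since $|g(\omega)-g(\omega^i)|\le c_i(X^\omega)^{1/2}$ and $\sum_ic_i^{1/2}\le\sqrt N$,
\[
\frac13\sum_\omega\big(g(\omega)-g(-\omega)-\rho(\omega)\big)_+^3\le\tau\sum_{\omega,i}\big(g(\omega)-g(\omega^i)\big)_+\le2^N\tau\sqrt N .
\]
Taking expectations, we obtain $\E\big(f(X)-f(X')-\rho(X,X')\big)_+^3\le3\tau\sqrt N$. With \eqref{est.rho}, this gives
\[
(\Var f(X))^{1/2}=\big(\E(f(X)-f(X'))_+^2\big)^{1/2}\le(3\tau\sqrt N)^{1/3}+(\tau N)^{-1/2}.
\]
Choose $\tau=N^{-4/5}$ and note that $(3^{1/3}+1)^2<6$.
\end{proof}

\section{Homogenization of General Systems}

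\subsection{Reduction to independent blocks}
Fix $Y\in\Y\setminus\{0\}$ and an integer $\ell\ge3$. Set
\[
n=\ell^{15},\qquad L=n\ell=\ell^{16},\qquad N=n^d,\qquad\square=(0,L)^d .
\]
For $b\in\{0,\dots,\ell-1\}$, define the system of corridors
\[
\Gamma_b=\{x\in\R^d:\ x_i\in[b-1,b]+\ell\Z\text{ for some }i\}.
\]
Almost every point lies in at most $d$ of the sets $\Gamma_b$. Let $M_b$ be the medium equal to $M$ outside $\Gamma_b$ and to the identity law on $\Gamma_b$, and let $F_b=M_b+J$.

The cube $\square$ is divided into the $N$ cells $\ell z+(0,\ell)^d$, $z\in\{0,\dots,n-1\}^d$. In such a cell, $M_0$ is determined by the restriction $X_z$ of $M(\ell z+\cdot)$ to $(0,\ell-1)^d$. By our two assumptions on $\PP$, the variables $X_z$ are independent and identically distributed.

\subsection{Finite volume correctors}

\begin{lemma}\label{lem.corr}
There exist a deterministic $P_\ell\in\Y$ with $|P_\ell|\le C\Lambda|Y|$, and random fields $V\in\V(\square)$ and $W\in\W(\square)$, such that
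\[
\E\av{F_0(Y+V)-P_\ell-W}{\square}^2\le C\Lambda^8\ell^{-1}|Y|^2 .
\]
\end{lemma}

\begin{proof}
Let $Z=Y+(\nabla\phi,q)\in Y+\V_\per(\square)$ satisfy $F_0(Z)\perp\V_\per(\square)$, with $\fint_\square\phi=0$. Then
\[
F_0(Z)=P+(\sigma,0),\qquad P=\fint_\square F_0(Z),
\]
where $\sigma$ is divergence free on the torus and has mean zero. Set $P_\ell=\E P$ and $\mathbf Z=(Z,F_0(Z))$. A cyclic shift of the variables $X_z$ translates $\mathbf Z$ on the torus. Hence the law of $\mathbf Z$ is invariant under translations by $\ell\Z^d$.

\emph{Step 1: Concentration of the Fourier coefficients.} For $j\in\Z^d$, let $\mathbf Z_j=\fint_\square\mathbf Z(x)e^{-2\pi ij\cdot x/L}\,dx$. Define
\[
c_z=\frac1{C_1\Lambda^2|Y|^2L^d}\int_{\ell z+(0,\ell)^d}|Z|^2 .
\]
By \eqref{est.apriori}, $\sum_zc_z\le1$ if $C_1$ is large. By translation invariance, $\E c_z\le1/N$. Let $f$ be a component of the real or imaginary part of $\mathbf Z_j$, divided by $C\Lambda^3|Y|$. Then \eqref{est.cert}, applied to unions of cells, gives \eqref{cond.cert}. By Lemma \ref{lem.var},
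\begin{equation}\label{est.Fourier}
\E|\mathbf Z_j-\E\mathbf Z_j|^2\le C\Lambda^6N^{-1/5}|Y|^2=C\Lambda^6\ell^{-3d}|Y|^2 .
\end{equation}
Translation invariance also gives $\E\mathbf Z_j=0$ for $0<|j|<n$.

\emph{Step 2: The potentials are small.} Let $S$ be the usual flux corrector \cite{JKO}. It is the periodic field of mean zero with $\Delta S^\alpha_{ik}=\partial_k\sigma^\alpha_i-\partial_i\sigma^\alpha_k$. It is skew-symmetric in $(i,k)$, and $(\nabla\cdot S)^\alpha_i:=\sum_k\partial_kS^\alpha_{ik}=\sigma^\alpha_i$. Use \eqref{est.Fourier} for $0<|j|\le\ell^{3/2}$, and Parseval's identity with \eqref{est.apriori} for larger $|j|$. Since $d\ge2$,
\begin{equation}\label{est.pot}
\begin{aligned}
\frac1{L^2}\,\E\fint_\square\big(|\phi|^2+|S|^2\big)&\le C\sum_{j\ne0}\frac{\E|\mathbf Z_j|^2}{|j|^2}\\
&\le C\big(\Lambda^6\ell^{3d/2-3d}+\Lambda^2\ell^{-3}\big)|Y|^2\le C\Lambda^6\ell^{-3}|Y|^2 .
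\end{aligned}
\end{equation}

\emph{Step 3: Cutting off.} Let $\Sigma\subset\square$ be the layer of width $L/\ell$ along $\partial\square$. It is a union of cells and has volume at most $2dL^d/\ell$. By translation invariance and \eqref{est.apriori},
\begin{equation}\label{est.layer}
\E\fint_\square\one_\Sigma\big(|\nabla\phi|^2+|\sigma|^2\big)\le C\Lambda^2\ell^{-1}|Y|^2 .
\end{equation}
Take $\eta\in C_c^\infty(\square)$ with $0\le\eta\le1$, $\eta=1$ on $\square\setminus\Sigma$ and $|\nabla\eta|\le C\ell/L$. Put
\[
V=(\nabla(\eta\phi),q),\qquad W=(\nabla\cdot(\eta S),0).
\]
Then $V\in\V(\square)$, and $W\in\W(\square)$ by skew-symmetry. Since $F_0$ is $C\Lambda$-Lipschitz,
\[
|F_0(Y+V)-P_\ell-W|\le C\Lambda\big|\nabla((1-\eta)\phi)\big|+|P-P_\ell|+\big|\nabla\cdot((1-\eta)S)\big| .
\]
The lemma follows from \eqref{est.pot}, \eqref{est.layer}, and \eqref{est.Fourier} with $j=0$.
\end{proof}

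\subsection{Convergence rate for the cell problem}

\begin{proof}[Proof of Theorem \ref{thm.cell}]
The case $Y=0$ is trivial. Let $Q$ have side $R\ge\ell^{17}$, and fix $b\in\{0,\dots,\ell-1\}$. By stationarity, Lemma \ref{lem.corr} applies to $M_b$, with the same $P_\ell$, in each translate of $\square$ by $(b,\dots,b)+L\Z^d$. Glue the resulting fields over the translates contained in $Q$, and extend them by zero. This gives $V_b\in\V(Q)$ and $W_b\in\W(Q)$. The uncovered part of $Q$ has volume fraction at most $CL/R\le C/\ell$. Hence the residual $G_b=F_b(Y+V_b)-P_\ell-W_b$ satisfies
\[
\E\av{G_b}Q^2\le C\Lambda^8\ell^{-1}|Y|^2 .
\]

Let $Z_b\in Y+\V(Q)$ be the solution for the medium $M_b$. Since $P_\ell+W_b\perp\V(Q)$, Lemma \ref{lem.energy} gives
\[
\av{F_b(Y+V_b)-F_b(Z_b)}Q\le C\Lambda\av{G_b}Q.
\]
Next compare $Z_b$ with $Z_{Q,Y}$ by \eqref{est.cert}. We obtain
\[
\av{F(Z_{Q,Y})-P_\ell-W_b}Q\le C\Lambda\av{G_b}Q+C\Lambda^2\av{\one_{\Gamma_b}Z_{Q,Y}}Q .
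\]
The field $Z_{Q,Y}$ does not depend on $b$, so
\[
\sum_b\av{\one_{\Gamma_b}Z_{Q,Y}}Q^2\le d\,\av{Z_{Q,Y}}Q^2\le C\Lambda^2|Y|^2.
\]
Squaring, averaging over $b$ and taking expectations, we find
\begin{equation}\label{est.Pl}
\E\min_{W\in\W(Q)}\av{F(Z_{Q,Y})-P_\ell-W}Q^2\le C\Lambda^{10}\ell^{-1}|Y|^2\qquad(R\ge\ell^{17}).
\end{equation}

Let $Q_R=(0,R)^d$. The elements of $\W(Q_R)$ have mean zero. So for all $R\ge\ell^{17}$, the vector $\E\fint_{Q_R}F(Z_{Q_R,Y})$ is within $C\Lambda^5\ell^{-1/2}|Y|$ of $P_\ell$. As $\ell$ is arbitrary, the limit
\[
\Mh(Y)=\lim_{R\to\infty}\E\fint_{Q_R}M(Z_{Q_R,Y})
\]
exists, and $|\Fh(Y)-P_\ell|\le C\Lambda^5\ell^{-1/2}|Y|$. For $Z=Z_{Q,Y}$ and $Z'=Z_{Q,Y'}$, the computation \eqref{eq.Hill} gives
\[
\fint_Q(M(Z)-M(Z'))\cdot(Y-Y')=\fint_Q(M(Z)-M(Z'))\cdot(Z-Z').
\]
By \eqref{cond.M} and Jensen's inequality, $\Mh$ is a law of contrast $\Lambda$. In particular
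\begin{equation}\label{est.deltabound}
\delta(Q,Y)\le\av{F(Z_{Q,Y})-\Fh(Y)}Q\le C\Lambda|Y| .
\end{equation}

If $R\ge3^{17}$, take $\ell=\lfloor R^{1/17}\rfloor$ in \eqref{est.Pl} and replace $P_\ell$ by $\Fh(Y)$. Otherwise use \eqref{est.deltabound}. This proves the second inequality in \eqref{est.cell}. The first holds because $\fint_QW=0$ and $\fint_QZ_{Q,Y}=Y$.
\end{proof}

\subsection{Global convergence rate}
Let $\mathcal G_h$ be the family of cubes $hz+(0,h)^d$, $z\in\Z^d$. According to the parity of $z$, it splits into $2^d$ classes, in each of which the cubes have mutual distance at least $h$.

\begin{proof}[Proof of Theorem \ref{thm.rate}]
Let $h=\e^{1/18}$. Below, $Q$ runs over the cubes of $\mathcal G_h$ contained in $D$, and $Z_{Q,Y}$ and $\delta(Q,Y)$ refer to the medium $M(\cdot/\e)$. Put $Y_Q=\fint_QZ^0$. The fractional Poincar\'e inequality on each $Q$, and the fractional Hardy inequality $\norm{\operatorname{dist}(\cdot,\partial D)^{-s}Z^0}_{L^2}\le C\norm{Z^0}_{H^s}$ for $s<1/2$ \cite[Section 1.4.4]{Gris}, give
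\[
\omega:=\Big\lVert Z^0-\sum_QY_Q\one_Q\Big\rVert_{L^2(D)}\le Ch^s\norm{Z^0}_{H^s(D)} .
\]

On $Q$, let $V=Z_{Q,Y_Q}-Y_Q$, and let $W$ be the minimizer in $\delta(Q,Y_Q)$. Set $V=W=0$ elsewhere. Then $V\in\V(D)$ and $W\perp\V(D)$. By the Lipschitz continuity of the laws,
\[
\norm{F^\e(Z^0+V)-\Fh(Z^0)-W}_{L^2(D)}\le\Xi^{1/2}+C\Lambda\omega,\qquad\Xi:=\sum_Q|Q|\,\delta(Q,Y_Q)^2 .
\]
By \eqref{eq.bvp} and Lemma \ref{lem.energy},
\begin{equation}\label{est.twoscale}
\norm{Z^\e-Z^0-V}_{L^2(D)}+\norm{F^\e(Z^\e)-\Fh(Z^0)-W}_{L^2(D)}\le C\Lambda\Xi^{1/2}+C\Lambda^2\omega .
\end{equation}
The fields $V$ and $W$ have mean zero on each $Q$, and their $L^2$ norms are at most $C\Lambda\norm{Z^0}_{L^2}$. So their $H^{-1}$ norms are at most $C\Lambda h\norm{Z^0}_{L^2}$. The displacement belonging to $V$ vanishes on each $\partial Q$, so its $L^2$ norm obeys the same bound.

It remains to estimate $\Xi$. Put $B=C_2\Lambda^{10}\e^{s/9}\norm{Z^0}^2_{H^s}$, with $C_2$ large. Since $(\e/h)^{1/17}=\e^{1/18}\le\e^{s/9}$, Theorem \ref{thm.cell} gives $\E\Xi\le B$. By \eqref{est.deltabound} and the embedding $H^s\subset L^{2d/(d-2s)}$, each term of $\Xi$ is at most $C\Lambda^2h^{2s}\norm{Z^0}^2_{H^s}\le B$. The terms in one parity class are independent, and $e^x\le1+2x$ on $[0,1]$. So their sum $\Xi'$ satisfies $\E\exp(\Xi'/3B)\le e^{2/3}<2$. By convexity, $\Xi\le\OO_1(3\cdot2^dB)$. With \eqref{est.twoscale}, this proves the error estimates.

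If $D=\R^d$, Lemma \ref{lem.energy} applied to $Z^0$ and its translates gives $\norm{Z^0}_{L^2}\le C\Lambda\norm G_{L^2}$ and $\norm{Z^0(\cdot+y)-Z^0}_{L^2}\le C\Lambda\norm{G(\cdot+y)-G}_{L^2}$. This implies the last assertion.
\end{proof}

\section{Large-Scale Regularity: Interior and Boundary Estimates}

From now on the medium is linear, and hence so is $\Mh$.

\subsection{The minimal scale}
By Section \ref{ss.const}, Theorem \ref{thm.cell} applies to $F^T=M^T-J$. Let $\delta^*(Q)^2$ be the sum of the corresponding quantities $\delta(Q,Y)^2$ over an orthonormal basis of $\Y$. For $Q$ of side $h\ge1$,
\begin{equation}\label{est.deltastar}
\delta^*(Q)\le C\Lambda,\qquad\E\,\delta^*(Q)^2\le C\Lambda^{10}h^{-1/17}.
\end{equation}
The next lemma is a quantitative form of Tartar's method of oscillating test functions \cite{Tar}. Compare the coarse-graining inequalities of \cite{AKM,AK}.

\begin{lemma}\label{lem.cg}
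Every solution $Z$ in a cube $Q$ satisfies $\big|\fint_Q(M-\Mh)Z\big|\le\delta^*(Q)\av ZQ$.
\end{lemma}

\begin{proof}
Write the homogenized map of $F^T$ as $A^T-J$. For each basis vector $Y$, there are $V\in\V(Q)$ and $W\in\W(Q)$ such that
\[
F^T(Y+V)=(A^T-J)Y+W+G_Y,\qquad\text{where }\sum_Y\av{G_Y}Q^2=\delta^*(Q)^2 .
\]
Since $FZ\perp V$ and $Z\perp W$,
\[
\fint_QFZ\cdot Y=\fint_QZ\cdot F^T(Y+V)=\fint_Q(A+J)Z\cdot Y+\fint_QZ\cdot G_Y .
\]
This is the claim with $A$ in place of $\Mh$. Apply it to $Z_{Q,Y}$, take expectations and let $Q$ grow to see that $A=\Mh$.
\end{proof}

\begin{lemma}\label{lem.scale}
For each $\gamma\in(0,1)$ there is a random variable $\X_\gamma\le\OO_d(C\Lambda^{172}\gamma^{-18})$ such that, for every $r\ge\X_\gamma$, there is $h>0$ with
\begin{equation}\label{est.scale}
\frac hr+\frac1{r^d}\sum_{Q\in\mathcal G_h,\ Q\subset B_r}|Q|\,\delta^*(Q)^2\le C\gamma\Big(\frac{\X_\gamma}r\Big)^{1/36}.
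\end{equation}
\end{lemma}

\begin{proof}
Let $t_0=\Lambda^{172}\gamma^{-18}$. For powers of two $r\ge t\ge t_0$, put $a=\gamma(t/r)^{1/36}$ and $h=(\Lambda^{10}/a)^{17}\ge1$. Then
\[
\frac{ar}{\Lambda^2h}=\frac t{t_0}\Big(\frac rt\Big)^{1/2}\ge1 .
\]
In particular $h/r\le a$. By \eqref{est.deltastar}, the second term in \eqref{est.scale} has mean at most $Ca$. It is a sum of at most $C(r/h)^d$ variables, each bounded by $C\Lambda^2(h/r)^d$. Apply Hoeffding's inequality in each parity class. For $C_3$ large, the probability that this term exceeds $C_3a$ is at most
\[
2^d\exp\big(-(a/\Lambda^2)^2(r/h)^d\big)\le2^d\exp\big(-(t/t_0)^d(r/t)^{d/2}\big).
\]
For fixed $t$, the sum of these probabilities over $r$ is at most $C\exp(-(t/t_0)^d)$. Let $\X_\gamma$ be the least $t$ for which none of these events occurs. It has the required tail. For a general $r\ge\X_\gamma$, use the $h$ that belongs to the next power of two.
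\end{proof}

\subsection{Excess quantities and properties}
We prove Theorems \ref{thm.int} and \ref{thm.bdry} together. In the interior case, take $D=\R^d$, $\zeta=0$ and $r_0=\alpha=1$. The letter $K$ denotes constants of the form $C\Lambda^\nu$ that do not depend on $\gamma$.

Let $Z=(\nabla u,p)$ be the given solution, and let $r<\min\{r_0,1\}$. For a field $G$, put
\[
[G]_r=r^{-1-d/2}\norm{\one_DG}_{H^{-1}(B_r)}.
\]
Define
\[
e(r)=r^{-d/2}\norm Z_{L^2(D_r)},\qquad H(r)=\min_{Y\in\Y}[Z-Y]_r ,
\]
and let $Y_r$ be a minimizer. For $0<\theta<1$ and constant $Y$ we have
\begin{equation}\label{est.basic}
[G]_r\le Cr^{-d/2}\norm G_{L^2(D_r)},\qquad[G]_{\theta r}\le\theta^{-1-d/2}[G]_r,\qquad|Y|\le C[Y]_r .
\end{equation}
The last inequality holds because $D_r$ contains a ball of radius comparable to $r$. From \eqref{est.basic} and Lemma \ref{lem.Cacc},
\begin{equation}\label{est.basic2}
H(r)+|Y_r|\le Ce(r),\qquad e(c_0r)\le C\Lambda^2\big(H(r)+|Y_r|\big).
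\end{equation}

\subsection{Excess decay estimate}

\begin{lemma}\label{lem.decay}
There exists $\theta\in[K^{-1},\min\{c_0,1/12\}]$, independent of $\gamma$, such that for $\e\X_\gamma\le r<\min\{r_0,1\}$,
\[
H(\theta r)\le\tfrac12H(r)+K\mu(r)^{1/(2d)}e(r),\qquad\text{where }\ \mu(r)=\zeta(r)+\gamma\Big(\frac{\e\X_\gamma}r\Big)^{1/36}.
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and write $\zeta$, $\mu$, $n$, $e$ for $\zeta(r)$, $\mu(r)$, $n_r$, $e(r)$. The number $\theta$ is chosen in Step 3. If $\mu>\theta$, the claim follows from $H(\theta)\le C\theta^{-d/2}e$. So assume $\mu\le\theta$. By Lemma \ref{lem.scale}, for the rescaled medium there is $h$ with
\begin{equation}\label{est.mu}
h+\sum_{Q\in\mathcal G_h,\ Q\subset B_1}|Q|\,\delta^*(Q)^2\le C\mu .
\end{equation}

\emph{Step 1: Boundary perturbation.} Let $T=\{x\cdot n>\zeta\}$ and $x_0=\zeta n$. Then $T\cap B_1\subset D$ and $|D_1\setminus T|\le C\zeta$. Let $\chi$ be a function of $x\cdot n$ that equals $1$ for $x\cdot n\le\zeta$ and $0$ for $x\cdot n\ge2\zeta$, with $|\nabla\chi|\le1/\zeta$. Put $Z_1=(\nabla(\chi u),0)$. The zero extension of $u$ vanishes for $x\cdot n\le-\zeta$. So the Poincar\'e inequality on segments parallel to $n$ gives $\norm{Z_1}_{L^2(B_{3/4})}\le Ce$. In $B_1$, the field $Z_1$ is supported in a set of measure at most $C\zeta$. In the interior case take $T=\R^d$, $x_0=0$ and $Z_1=0$.

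The displacement of $Z-Z_1$ vanishes on $\partial T$, and in $T\cap B_1$,
\begin{equation}\label{eq.perturbed}
\Fh(Z-Z_1)=FZ+G,\qquad G=(\Mh-M)Z-\Fh Z_1 .
\end{equation}

\emph{Step 2: Approximation by a homogenized solution.} Fix $\eta\in C_c^\infty(B_{3/4})$ with $\eta=1$ on $B_{1/2}$. We claim that
\begin{equation}\label{est.G}
\norm{\eta G}_{H^1(T)^*}\le C\Lambda\mu^{1/(2d)}e .
\end{equation}
Let $\Psi$ be the product of $\eta$ and a field of norm one in $H^1(T)$. By H\"older's inequality and the embedding $H^1\subset L^{2d/(d-1)}$, every function $g$ satisfies
\begin{equation}\label{est.Holder}
\norm{g\Psi}_{L^2(T)}\le C\norm g_{L^{2d}(B_1)}.
\end{equation}
For a cube $Q\in\mathcal G_h$ contained in $T\cap B_1$, Lemma \ref{lem.cg} and the Poincar\'e inequality give
\[
\Big|\int_Q(\Mh-M)Z\cdot\Psi\Big|\le\big(\delta^*(Q)\norm\Psi_{L^2(Q)}+C\Lambda h\norm{\nabla\Psi}_{L^2(Q)}\big)\norm Z_{L^2(Q)} .
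\]
Sum over these cubes and use \eqref{est.Holder} with $g=\sum\delta^*(Q)\one_Q$. By \eqref{est.mu} and $\delta^*\le C\Lambda$, we have $\norm g_{L^{2d}}\le C\Lambda\mu^{1/(2d)}$. The rest of $T\cap B_1$ and the support of $Z_1$ have measure at most $C\mu$. Their contributions are bounded by \eqref{est.Holder}, with $g$ their indicator function. This proves \eqref{est.G}.

Let $Z_2\in\V(T)$ satisfy $\Fh Z_2-\eta G\perp\V(T)$, and put $Z^0=Z-Z_1-Z_2$. By \eqref{eq.perturbed}, $Z^0$ is a solution for the constant law $\Mh$ in $T\cap B_{1/2}$, and it vanishes on $\partial T$. In $B_{1/2}$,
\[
\one_DZ-\one_TZ^0=\one_{D\setminus T}Z+\one_TZ_1+\one_TZ_2 .
\]
The first two terms are supported in a set of measure at most $C\mu$, and are estimated as above. The third is estimated by Lemma \ref{lem.const}(i) and \eqref{est.G}. Thus
\begin{equation}\label{est.approx}
\norm{\one_DZ-\one_TZ^0}_{H^{-1}(B_{1/2})}\le K\mu^{1/(2d)}e,\qquad\norm{\one_{D\setminus T}}_{H^{-1}(B_{1/2})}\le C\mu^{1/(2d)} .
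\end{equation}

\emph{Step 3: Decay.} Apply Lemma \ref{lem.const}(ii) in $B_{1/4}(x_0)\subset B_{1/2}$, taking for $Y$ the minimizer of $H(1)$. By \eqref{est.approx} and \eqref{est.basic2},
\[
|Z^0(x_0)|\le Ke,\qquad\norm{\nabla Z^0}_{L^\infty(T\cap B_{c_1/4}(x_0))}\le K_1H(1)+K\mu^{1/(2d)}e ,
\]
where $K_1=C\Lambda^\nu$ does not depend on $\theta$. If $\theta\le c_1/8$, then $B_\theta\subset B_{2\theta}(x_0)\subset B_{c_1/4}(x_0)$. Using \eqref{est.approx} once more, we get
\begin{align*}
H(\theta)\le[Z-Z^0(x_0)]_\theta&\le C\theta\norm{\nabla Z^0}_{L^\infty(T\cap B_{2\theta}(x_0))}+K\theta^{-1-d/2}\mu^{1/(2d)}e\\
&\le CK_1\theta H(1)+K\theta^{-1-d/2}\mu^{1/(2d)}e .
\end{align*}
It remains to choose $\theta=\min\{c_0,\,1/12,\,c_1/8,\,(2CK_1)^{-1}\}$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorems \ref{thm.int} and \ref{thm.bdry}]
Let $\gamma\in(0,1)$, to be chosen, and set
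\[
\X=\max\{\X_\gamma,\gamma^{-1/\alpha}\},\qquad s_j=\theta^j\min\{r_0/2,\gamma^{1/\alpha}\}.
\]
Suppose that $s_0\ge\e\X$, and let $k$ be the last index with $s_k\ge\e\X$. For $0\le j\le k$,
\[
\mu(s_j)\le C\gamma\big(\theta^{j\alpha}+\theta^{(k-j)\alpha}+\theta^{(k-j)/36}\big).
\]
Since $\theta\le1/12$, it follows that $\sum_{j\le k}\mu(s_j)^{1/(2d)}\le C\gamma^{1/(2d)}$. Put $e^*=\max_{j\le k}e(s_j)$. Summing Lemma \ref{lem.decay} over $j$ gives
\[
\sum_{j\le k}H(s_j)\le Ce(s_0)+K\gamma^{1/(2d)}e^* .
\]
By \eqref{est.basic}, $|Y_{s_{j+1}}-Y_{s_j}|\le K(H(s_j)+H(s_{j+1}))$. Therefore
\[
\max_{j\le k}\big(H(s_j)+|Y_{s_j}|\big)\le Ke(s_0)+K\gamma^{1/(2d)}e^* .
\]
As $K^{-1}\le\theta\le c_0$, \eqref{est.basic2} gives $e(s_{j+1})\le K(H(s_j)+|Y_{s_j}|)$. We conclude that
\[
e^*\le K_2e(s_0)+K_2\gamma^{1/(2d)}e^*,
\]
where $K_2=C\Lambda^\nu\ge1$ does not depend on $\gamma$.

Choose $\gamma=(2K_2)^{-2d}$. Then $e^*\le2K_2e(s_0)$, and hence $e(r)\le2\theta^{-d/2}K_2e(s_0)$ for all $r\in[\e\X,s_0]$. With this $\gamma$, Lemma \ref{lem.scale} gives $\X\le\OO_d(C\Lambda^\nu)$, and $s_0^{-1}\le C\Lambda^\nu$. For $s_0\le r\le1$ we have the trivial bound $r^{-d/2}\norm Z_{L^2(D_r)}\le s_0^{-d/2}\norm Z_{L^2(D_2)}$, which also covers the case $s_0<\e\X$. Since $|D_r|$ is comparable to $r^d$, both theorems follow.
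\end{proof}

\end{document}
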